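\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4}
\newcommand{\1}{\mathbf 1}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\h}{\mathfrak h}
\newcommand{\g}{\mathfrak g}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ve}{\varepsilon}
\newcommand{\tV}{\widetilde V}
\def\<{\langle}
\def\>{\rangle}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\begin{center}
{\Large\bf On free boson realizations of unitary\\[2pt] vertex operator algebras}
\end{center}
\begin{center}
Claude\\
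Autonomous unpublished manuscript
\end{center}

\begin{abstract}
It is shown that every simple unitary vertex operator algebra with finitely many strong generators embeds in the tensor product of a Heisenberg vertex operator algebra and a unitary, rational, $C_2$-cofinite vertex operator algebra. The embedding respects the grading and the antilinear involution, and it changes the Virasoro vector only by a background charge. In particular, every such algebra is a vertex subalgebra of a rational one. Also, it is either $C_2$-cofinite or has irreducible unitary modules of all lowest weights $h\ge (c-1)/24$.
\end{abstract}

\section{Introduction}

The subject of this paper is the structure of unitary vertex operator algebras which need not be $C_2$-cofinite. Let $V$ be simple, unitary and strongly finitely generated, of central charge $c$. We construct an embedding
\[
\nu:V\longrightarrow M(\h)\otimes W,\qquad
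\nu(\omega)=\omega_\h+\omega_W+L(-1)\rho ,
\]
where $M(\h)$ is the Heisenberg vertex operator algebra of a Euclidean space $\h$, $\rho\in\h$, and $W$ is unitary, rational and $C_2$-cofinite. Thus $c=\dim\h+c_W+12(\rho,\rho)$. The same holds for all unitary subalgebras of such algebras, and hence for all their unitary cosets.

The model is the parafermion construction, in which removing the free bosons from an affine vertex operator algebra leaves the algebra $K(\g,k)$. Dong and Wang \cite{DW} used the positive hermitian form to reduce the $C_2$-cofiniteness of $K(\g,k)$ to rank one, and the proof was completed in \cite{ALY}. Their argument has since become a general criterion \cite{DJX}. Rationality and $C_2$-cofiniteness are now known to be equivalent for simple unitary vertex operator algebras \cite{DRXZ}. Also, the first implies the second for simple, strongly finitely generated algebras of CFT type \cite{DGRZ}.

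These results decide when $V$ is $C_2$-cofinite, but they do not describe $V$ when it is not. For the Virasoro algebra with $c\ge1$ and the $W_3$-algebra with $c\ge2$ there are explicit Miura realizations by free bosons with a background charge, and these account for unitarity \cite{BS}, \cite{CTW2}. Our theorem says that this mechanism is the general one, provided that a rational factor is allowed. Realizations with a $C_2$-cofinite factor were proposed in \cite{BMR} for the nonunitary algebras coming from four-dimensional theories.

The main idea is to study the vectors which the argument of \cite{DW} rules out, namely vectors of large weight orthogonal to $C_2(V)$. After rescaling they converge to a translation invariant ground state on the line with nonzero energy density. This state is not scale invariant. Nevertheless, by a theorem of Borchers, the modular group of a half-line provides new dilations. We show that every field of $V$ is a finite sum of fields homogeneous for these dilations. The homogeneous fields generate a larger unitary vertex operator algebra, in which the weight one component of $\omega$ is a free boson that splits off. The remaining factor has central charge at most $c-1$, and we conclude by induction.

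Several ingredients have precedents. Ground states of the Virasoro and Heisenberg nets were studied in \cite{T}, and the use of modular groups to enlarge a net goes back to \cite{GLW}. A scaling limit of $V$ at a point of its associated variety is constructed in \cite{DGRZ}, as an associated graded algebra. Functionals built from large weights of $V/C_2(V)$ occur in \cite{DRXZ}. Section 3 adapts the estimates of \cite{Bu}, the local energy bounds of \cite{CTW1}, the smoothing argument of \cite{DSW} and the compactness method of \cite{HO}. We do not claim that the realization is unique. We also do not decide whether the energy bound which replaces strong finite generation in Theorem \ref{main} is automatic.

Section 2 contains the setting and the results we quote. Section 3 gives the analytic estimates. The main theorem is proved in Section 4, and Section 5 draws consequences. We use the basic theory of vertex algebras \cite{FLM}, \cite{K} and of smeared vertex operators and von Neumann algebras \cite{CKLW} freely.

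\section{Unitary vertex algebras and ground states}

We write $T$ for the translation operator. For homogeneous $a$ we put $a[m]=a_{\wt a-1+m}$, so that $a[m]$ lowers weights by $m$. The letter $C$ denotes constants which may change from line to line.

A \emph{unitary vertex algebra} is a vertex algebra $V=\bigoplus_{n\ge0}V_n$ of countable dimension with $V_0=\C\1$, together with a Virasoro vector $\omega$, an antilinear involutive automorphism $\theta$ fixing $\omega$, and a positive definite hermitian form such that $(\1,\1)=1$ and
\begin{equation}\label{inv}
(Y(a,z)u,v)=\bigl(u,Y(e^{zL(1)}(-z^{-2})^{L(0)}\theta a,z^{-1})v\bigr).
\end{equation}
We do not assume $\dim V_n<\infty$. With that condition we get exactly the simple unitary vertex operator algebras of \cite{DL}. In any case $V$ is simple and is a direct sum of highest weight modules for the Virasoro algebra. We denote the projection onto weight zero by $\ve$.

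For a Euclidean space $\h$, the Heisenberg algebra $M(\h)$ is generated by $\theta$-fixed vectors $x\in\h$ of weight one with $x_0y=0$ and $x_1y=-(x,y)\1$. Its usual Virasoro vector is denoted by $\omega_\h$.

Let $A$ be any vertex algebra with an antilinear involutive automorphism $\theta$. Let $\tau$ be a functional on $A$ with $\tau(\1)=1$ and $\tau T=0$. Suppose that each series $\tau(Y(a^1,z_1)\cdots Y(a^k,z_k)\1)$ is the expansion of a rational function $\<a^1(z_1)\cdots a^k(z_k)\>$. We call $\tau$ a \emph{ground state} if there are a Hilbert space $\cH$, a self-adjoint operator $H\ge0$, and a total family of vectors $|a^1(z_1)\cdots a^k(z_k)\>$, with distinct $z_j$ in the upper half-plane, such that
\[
\bigl(|a^1(z_1)\cdots\>,|b^1(w_1)\cdots\>\bigr)
=\<(\theta b^1)(\bar w_1)\cdots a^1(z_1)\cdots\>
\]
and $e^{izH}$ translates all the points by $z$ for $\im z\ge0$. These vectors are holomorphic in the $z_j$ and obey the operator product expansion, because their inner products do.

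We say that $a\in A$ is \emph{bounded} for $\tau$ if there are $C$ and $m$ such that for $0<s\le1$ the map
\begin{equation}\label{bdd}
|b^1(z_1)\cdots b^k(z_k)\>\longmapsto|a(is)\,b^1(z_1+2is)\cdots b^k(z_k+2is)\>
\end{equation}
has norm at most $Cs^{-m}$.

Let $\cH^t$ be the scale of spaces with norms $\|(1+H)^t\xi\|$, let $\cH^\infty=\bigcap_t\cH^t$, and let $P_E$ be the spectral projection for $H\le E$. A \emph{field} is a bounded operator $\phi:\cH^k\to\cH^{-k}$ for some $k$. By a dyadic decomposition of the spectrum, $a$ is bounded if and only if \eqref{bdd} equals $e^{-sH}\phi_ae^{-sH}$ for a field $\phi_a$. Put $\phi(x)=e^{ixH}\phi e^{-ixH}$ and $\phi(f)=\int f(x)\phi(x)\,dx$ for $f\in C_c^\infty(\R)$. Since $[H,\phi(f)]=i\phi(f')$, we have
\begin{equation}\label{smear}
\|\phi(f):\cH^{k+j}\to\cH^{j-k}\|\le C_j\,\|\phi:\cH^k\to\cH^{-k}\|\sum_{l\le j}\|f^{(l)}\|_{L^1}.
\end{equation}
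So $\phi(f)$ preserves $\cH^\infty$. Two fields are \emph{mutually local} if the smeared operators commute whenever the supports are disjoint.

The next lemma is a form of the usual reconstruction from correlation functions (cf.\ \cite{GG}).

\begin{lem}\label{rec}
Let $\mathcal F$ be a space of mutually local fields, closed under adjoints, with a cyclic unit vector $\Omega\in\ker H$. Then $\mathcal F$ generates a vertex algebra $A$ with an involution $\theta$ extending the adjoint. The vacuum expectation values define a ground state $\tau$ of $A$ realized on $\cH$. The map $u\mapsto|u(i)\>$ is injective, and every element of $A$ is bounded.
\end{lem}

\begin{proof}
A commutator $[\phi(x),\psi(y)]$ is a distribution of finite order supported on $x=y$, so it is killed by a power $(x-y)^N$. Hence
\[
\prod_{j<l}(x_j-x_l)^{N_{jl}}\,\phi^1(x_1)\cdots\phi^k(x_k)\Omega
\]
does not depend on the order of the fields. It has only nonnegative frequencies in the last variable, and therefore in each variable. So it extends holomorphically to all $\im z_j>0$. Its inner product with $\Omega$ also has only nonpositive frequencies, and is a polynomial. This gives the vectors $|\phi^1(z_1)\cdots\phi^k(z_k)\>$ and rational correlation functions.

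Let $A\subset\cH$ be spanned by the iterated residues
\[
\phi^1_{n_1}\cdots\phi^k_{n_k}\1=\operatorname{Res}_{w_1}\cdots\operatorname{Res}_{w_k}
w_1^{n_1}\cdots w_k^{n_k}\,|\phi^1(i+w_1)\cdots\phi^k(i+w_k)\>.
\]
A linear combination of these is zero exactly when all its correlation functions with further fields vanish. Hence the operators $\phi_n$ and the involution $\theta$ are well defined. The series $\sum\phi_nw^{-n-1}$ are mutually local, regular on $\Omega$, and translation covariant for $T=iH$. By \cite[Theorem 4.5]{K}, $A$ is a vertex algebra. Taking residues at several points shows that $\tau(u)=(u,\Omega)$ is a ground state, with $|u(i)\>=u$.

The generators are bounded. Suppose that $a$ and $b$ are bounded, and replace $a(is)$ in \eqref{bdd} by $(z-is)^Na(z)b(is)$ with $N$ large. On each vector the result is holomorphic for $|z-is|\le s/2$. If $\im z\ne s$, the map is a product of the two fields and three semigroup factors, so its norm is at most $C|\im z-s|^{-K}$ for some $K$. The logarithm of this bound is integrable on the circle $|z-is|=s/2$. By subharmonicity the norm is at most $Cs^{-K}$ for $|z-is|\le s/4$. Cauchy's formula now shows that every $a_nb$ is bounded.
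\end{proof}

Let $V$ be unitary. Then $\ve$ is a ground state, realized on the completion $\cH$ of $V$ by the Cayley transform $e^{i\sigma}=(1+ix)/(1-ix)$. Explicitly, $\phi_{Ta}(x)=\phi_a'(x)$, and for $a$ quasi-primary of weight $h$,
\[
\phi_a(x)=\Bigl(\frac{2i}{1+x^2}\Bigr)^h\sum_ma[m]e^{-im\sigma},
\qquad H=L(0)+\tfrac12\bigl(L(1)+L(-1)\bigr).
\]
The norm of $|u(i)\>$ shows that
\begin{equation}\label{pos}
(-1)^w(\theta u)_{2w-1}u>0\qquad(0\ne u\in V_w).
\end{equation}
We call $V$ \emph{bounded} if all its elements are bounded for $\ve$. This property passes to $\theta$-stable graded subalgebras, since their correlation functions are obtained by restriction.

\begin{lem}\label{unit}
Let $V=\bigoplus_{n\ge0}V_n$ be a vertex algebra of countable dimension with $V_0=\C\1$, a Virasoro vector $\omega$ and an antilinear involutive automorphism $\theta$ fixing $\omega$. If $L(1)V_1=0$ and \eqref{pos} holds, then $V$ is unitary.
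\end{lem}

\begin{proof}
There is an invariant symmetric bilinear form $B$ with $B(\1,\1)=1$ \cite{L}, \cite{R}, and $V$ is spanned by translates of quasi-primary vectors. Put $(u,v)=B(u,\theta v)$. For quasi-primary $u$ the number $(u,u)$ is \eqref{pos}. Positivity on the translates follows from the $sl_2$ relations.
\end{proof}

Let $\cS\subset\cH^\infty$ be the space of smooth vectors for $L(0)$. For a smooth vector field $g\partial_x$ on the circle $\R\cup\{\infty\}$ put $\Theta(g)=-\frac1{2\pi}\phi_\omega(g)$. Let $D_\lambda$ implement the dilation $x\mapsto\lambda x$. Then $\Theta(1)=H$, $D_\lambda HD_\lambda^{-1}=\lambda H$, $D_\lambda\phi_a(x)D_\lambda^{-1}=\lambda^{\wt a}\phi_a(\lambda x)$, and
\begin{equation}\label{Hl}
H_\lambda:=\Theta(1+x^2/\lambda^2)=\frac2\lambda D_\lambda L(0)D_\lambda^{-1}.
\end{equation}
If $V$ is bounded, its modes satisfy polynomial bounds in $L(0)$. So the smeared vertex operators on the circle act continuously on $\cS$, and the commutator formula shows that they commute for disjoint supports.

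We will use the following known results.

\begin{thm}\label{known}
(1) \cite{TL} Let $K\ge0$ be self-adjoint and let $S$ be symmetric on its smooth vectors. Suppose that $S$ and $[K,S]$ are bounded from level $t+1$ to level $t$ in the scale of $K$, for all $t$. Then $S$ is essentially self-adjoint, and $e^{isS}$ is a differentiable group of continuous operators on the smooth vectors.

(2) \cite{GW}, \cite{TL}, \cite{FH} For a unitary $V$ and real $g$, part (1) applies to $\Theta(g)$ and $L(0)$. The groups $e^{is\Theta(g)}$ come from a strongly continuous projective unitary representation $U$ of $\mathrm{Diff}^+(S^1)$, and $U(\gamma)\Theta(g)U(\gamma)^*-\Theta(\gamma_*g)$ is a scalar. If $g\ge0$, then $\Theta(g)$ has a lower bound depending only on $c$ and on the $C^2$-norm of the vector field on the circle.

(3) \cite{MTW} A diffeomorphism covariant conformal net $\cA$ is split: if $I,J$ have disjoint closures, then $x\otimes y\mapsto xy$ extends to an isomorphism $\cA(I)\bar\otimes\cA(J)\to\cA(I)\vee\cA(J)$.

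(4) \cite{Bo} Let $\Omega$ be cyclic and separating for a von Neumann algebra $\cM$, with modular operator $\Delta$. If $H\ge0$, $H\Omega=0$ and $e^{itH}\cM e^{-itH}\subset\cM$ for $t\ge0$, then $\Delta^{is}H\Delta^{-is}=e^{-2\pi s}H$.

(5) \cite{DRXZ} A simple unitary $C_2$-cofinite vertex operator algebra is rational, and its irreducible modules have nonnegative lowest weights.
\end{thm}

\section{Energy bounds}

In this section we show that strongly finitely generated unitary algebras are bounded, and that bounded ones have finite-dimensional weight spaces. The first lemma is essentially in \cite{Bu}.

\begin{lem}\label{count}
Let $B$ be an operator with an adjoint on an inner product space. Let $Z$ be a $B$-stable subspace on which $B^q=0$ and $([B,B^*]u,u)\le\kappa\|u\|^2$, where $\kappa\ge0$. Then $\|B|_Z\|^2\le q\kappa$.
\end{lem}

\begin{proof}
If $u=Bv\ne0$, then $\|u\|^4\le\|v\|^2\|B^*u\|^2\le\|v\|^2(\|Bu\|^2+\kappa\|u\|^2)$. So $\|Bv\|^2/\|v\|^2\le\|Bu\|^2/\|u\|^2+\kappa$, and we iterate.
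\end{proof}

Let $V$ be unitary and let $Z\subset V$ be a finite-dimensional graded subspace. For homogeneous $u$, let $\|u\|_{Z,N}$ be the supremum of $|(\sum_mF_mu[m]v,v')|$, taken over unit vectors $v,v'\in Z$ and trigonometric polynomials $F=\sum_{|m|\le N}F_me^{im\sigma}$ with $\frac1{2\pi}\int|F|\le1$.

\begin{lem}\label{dyadic}
Let $a\in V_h$ satisfy $a[m]^*=a[-m]$, and let $m_0\ge1$. Suppose that $Z$ is stable under $a[m]$ for $m\ge m_0$ and that its weights lie in an interval of length $\ell$. For $1\le N\le\ell$ and $|c_m|\le1$,
\[
\Bigl\|\sum_{m_0\le m\le N}c_ma[m]\Big|_Z\Bigr\|^2\le C_h\,\ell\sum_{j\ge1}N^j\|a_ja\|_{Z,N}.
\]
\end{lem}

\begin{proof}
Antisymmetrizing the commutator formula removes the term $j=0$:
\[
[a[m],a[m']]=\frac12\sum_{j\ge1}\left(\binom{m+h-1}j-\binom{m'+h-1}j\right)(a_ja)[m+m'].
\]
Let $B$ be the part of our sum with $M\le m<2M$, where $M\le N$. Then $[B,B^*]$ is a sum of the fields $a_ja$, $j\ge1$, smeared with trigonometric polynomials of degree less than $M$. By the Cauchy--Schwarz inequality these have $L^1$-norm at most $CM^{j+1}$. Also $B^q=0$ on $Z$ for some $q\le2\ell/M$. Lemma \ref{count} gives $\|B|_Z\|^2\le C\ell\sum_{j\ge1}M^j\|a_ja\|_{Z,N}$. Now sum the square roots over $M=1,2,4,\dots$.
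\end{proof}

\begin{prop}\label{sfg}
A strongly finitely generated unitary vertex algebra is bounded.
\end{prop}

\begin{proof}
We may take as strong generators $\omega$ and finitely many primary vectors, each with $x[m]^*=x[-m]$. Fix $n\ge1$ and let $\Pi$ project onto $Z=V_{\le n}$. Put $\|u\|_n=\|\Pi Y(u,1)\Pi\|$. Averaging over rotations gives $\|u\|_{Z,n}\le\|u\|_n$. Let $K\ge1$ be the least number such that
\[
\Bigl\|\Pi\sum_mc_mx[m]\Pi\Bigr\|\le(Kn)^{\wt x}
\]
for all generators $x$ and all $|c_m|\le1$. We claim that
\begin{equation}\label{comp}
\|u\|_n\le C_u(Kn)^{\wt u}
\end{equation}
with $C_u$ independent of $n$. By induction on the weight it suffices to take $u=x_{-j-1}b$, where $x$ is a generator of weight $h$. Then $Y(u,1)$ is the normally ordered product of $\sum_m\binom{-m-h}jx[m]$ and $Y(b,1)$. Move the modes with $-h<m<0$ to the left of $Y(b,1)$. This adds fixed multiples of $Y(x_lb,1)$ with $l\ge0$, which have smaller weight. Now all modes on the left raise the weight and none on the right does, so $\Pi$ can be inserted between the factors. The claim follows.

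For a generator $x$ of weight $h$, Lemma \ref{dyadic} and \eqref{comp} bound the part with $m>0$ by $Cn^hK^{h-1}$. The part with $m<0$ has the same bound. The zero mode of $\omega$ has norm at most $n$ on $Z$. If $x$ is primary, put $k=n+1$. Since $[x[k],L(-k)]=hk\,x[0]$ and $x[k]\Pi=0$, we have $hk\,x[0]\Pi=\Pi x[k]L(-k)\Pi$. Moreover
\[
\|L(-k)\Pi\|^2\le Cn^3,\qquad
\|x[-k]\Pi\|^2=\|\Pi[x[k],x[-k]]\Pi\|\le C(Kn)^{2h-1}.
\]
So $\|x[0]\Pi\|\le Cn^hK^{h-1/2}$. By minimality, either $K=1$ or $K^h\le CK^{h-1/2}$ for some $h$. Hence $K$ is bounded independently of $n$, and $\|u\|_n\le C_un^{\wt u}$.

For quasi-primary $a$ of weight $h$, this estimate, \eqref{Hl} and a dyadic decomposition give
\[
|(\phi_a(0)\xi,\eta)|\le C\|(1+H_\lambda)^{h+1}\xi\|\,\|(1+H_\lambda)^{h+1}\eta\|\qquad(\xi,\eta\in\cS)
\]
uniformly in $\lambda\ge1$. Letting $\lambda\to\infty$ replaces $H_\lambda$ by $H$.
\end{proof}

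Next we localize the bounds.

\begin{lem}\label{local}
Let $V$ be unitary and bounded, and let $I$ be a compact interval. Let $g\in C_c^\infty(\R)$ satisfy $0\le g\le1$ and $g=1$ near $I$. For each $a\in V$ there are $C,d,k$ such that
\begin{equation}\label{loc}
\|\phi_a(f)\xi\|\le C\|f\|_{C^d}\sum_{j\le k}\|\Theta(g)^j\xi\|
\qquad(\xi\in\cS,\ \supp f\subset I).
\end{equation}
\end{lem}

\begin{proof}
Conjugate the inequality $\|H^j\xi\|\le C\|(1+L(0))^j\xi\|$ by $D_\lambda$ and use \eqref{smear}. This gives
\begin{equation}\label{glob}
\|\phi_a(f)\xi\|\le C\|f\|_{C^d}\|(1+H_\lambda)^k\xi\|
\end{equation}
uniformly in $\lambda\ge1$. Put $m_\lambda=1+x^2/\lambda^2$ and $g_\lambda=gm_\lambda+\delta(1-g)m_1$. For large $\lambda$ choose $\delta>0$ so that $\int dx/g_\lambda=\int dx/m_\lambda=\pi\lambda$. Then $\delta\to0$, so $g_\lambda\partial_x\to g\partial_x$ smoothly on the circle.

The two positive vector fields have the same period and agree near $I$. Hence some diffeomorphism $\gamma$, equal to the identity near $I$, carries $m_\lambda\partial_x$ to $g_\lambda\partial_x$. The compactly supported diffeomorphisms of an open interval form a simple group, so $\gamma$ is a product of flows supported away from $I$. Therefore $U(\gamma)$ commutes with $\phi_a(f)$. Also $U(\gamma)H_\lambda U(\gamma)^*=\Theta(g_\lambda)+\beta_\lambda$. Here $-\beta_\lambda\le0$ is the bottom of the spectrum of $\Theta(g_\lambda)$, so $\beta_\lambda$ is bounded by Theorem \ref{known}(2). Conjugate \eqref{glob} by $U(\gamma)$ and let $\lambda\to\infty$.
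\end{proof}

\begin{lem}\label{strong}
Let $\phi_a$, $a\in V$, be mutually local fields on any Hilbert space, with $\phi_a^*=\phi_{\theta a}$. Assume that \eqref{loc} holds on $\cH^\infty$ and that Theorem \ref{known}(1) applies to $\Theta(g)$ and $H$. If $f$ and $f_1$ are supported in disjoint compact intervals, then the closures of $\phi_a(f)$ and $\phi_b(f_1)$ generate commuting von Neumann algebras. The same conclusion holds for the smeared vertex operators of a bounded unitary $V$.
\end{lem}

\begin{proof}
Choose $g$ for $f$ as in Lemma \ref{local}, with support disjoint from $\supp f_1$. Let $S$ be the closure of $\Theta(g)$. The space $\cH^\infty$ is invariant under $e^{isS}$, so it is a core for $S^k$. By \eqref{loc} the operator $X=\overline{\phi_a(f)}(S+i)^{-k}$ is bounded.

Let $\psi$ be any smeared field supported away from $\supp g$. Differentiation shows that $e^{isS}$ commutes with $\psi$. Hence
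\[
(y\psi\xi,\eta)=(y\xi,\psi^*\eta)\qquad(\xi,\eta\in\cH^\infty)
\]
holds for every bounded function $y$ of $S$. By locality it then holds for $y=X$ and $y=X^*$. Smooth averages of small translates of $y$ preserve $\cH^\infty$, commute there with $\phi_b(f_1)$, and converge strongly to $y$. So the von Neumann algebra generated by $S$ and $X$ commutes with $\overline{\phi_b(f_1)}$. The operator $\overline{\phi_a(f)}$ is the closure of $X(S+i)^k$, and so it is affiliated with this algebra.

For the last assertion use $L(0)$, $\cS$ and rotations in place of $H$, $\cH^\infty$ and translations.
\end{proof}

\begin{prop}\label{finite}
A bounded unitary vertex algebra has finite-dimensional weight spaces.
\end{prop}

\begin{proof}
Let $\cA(I)$ be generated by the closures of the primary fields and of $\Theta$, smeared in the interval $I$ of the circle. These algebras are local by Lemma \ref{strong}, and $\Omega=\1$ is cyclic. Differentiation along a flow shows that $U(\gamma)$ transforms a primary field as a density. So $\cA$ is a diffeomorphism covariant conformal net with a unique vacuum. Write $x(t)=e^{itH}xe^{-itH}$ and $I=(-1,1)\subset\R$. We need three facts.

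(i) \emph{The map $x\mapsto e^{-H}x\Omega$ is compact on $\cA(I)$.} Let $x_j$ be a bounded sequence tending weakly to zero. By the split property, $(e^{itH}x_j\Omega,x_j\Omega)=(x_j^*x_j(t)\Omega,\Omega)\to0$ for $t>2$. These functions are uniformly bounded and holomorphic in the upper half-plane, so they also tend to zero at $t=2i$. This proves (i), since the unit ball is weakly sequentially compact.

(ii) \emph{If $x=x^*\in\cA((-1,2))$, then $\|P_E(x-(x\Omega,\Omega))P_E\|\le CE\|x\|$.} Choose a smooth even real function $\chi$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Let $x_M$ be $x(t)$ smeared with the function whose Fourier transform is $\chi(\cdot/M)$. Then $P_Ex_EP_E=P_ExP_E$. By locality and the mean ergodic theorem, $x_M\to(x\Omega,\Omega)$ weakly as $M\to0$.

We have $x_M-x_{M/2}=B+B^*$, where $B=\int Mk(Mt)x(t)\,dt$ lowers $H$ by at least $M/2$ and $k$ is a fixed Schwartz function. The commutator $[x(t),x(s)]$ is antisymmetric and vanishes for $|t-s|>3$. Therefore
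\[
\|[B,B^*]\|\le2\|x\|^2\int_{|t-s|\le3}M^2\bigl|\im\bigl(k(Mt)\overline{k(Ms)}\bigr)\bigr|\,dt\,ds\le CM^2\|x\|^2.
\]
Lemma \ref{count} gives $\|BP_E\|^2\le CEM\|x\|^2$. Summing over $M=E,E/2,\dots$ proves (ii). From now on fix $0<E<1$ with $CE\le\frac12$.

(iii) \emph{If $x_j\in\cA(I)$ is a bounded sequence and $x_j\Omega\to0$, then $\|x_jP_{E/2}\|\to0$.} Put $y_j=\int_0^1(x_j^*x_j)(t)\,dt$. Let $Q_j$ be its spectral projection for $[0,\delta_j]$, where $\delta_j\to0$ so slowly that $(Q_j\Omega,\Omega)\to1$. For unit vectors $\eta$ we have $\int_0^1\|x_je^{-itH}Q_j\eta\|^2dt\le\delta_j$. Subharmonicity of the logarithm of the norm in the lower half-plane gives $\|x_je^{-sH}Q_j\|\to0$ for each $s>0$. Hence $\|x_jF(H)Q_j\|\to0$ for every continuous $F$ supported in $[0,E]$. By (ii), $P_EQ_jP_E\ge\frac14P_E$ for large $j$. Thus $\|x_jF(H)\|\to0$, which proves (iii).

It suffices to show that the primary vectors of a given weight $h\ge1$ form a finite-dimensional space. Give this space the norm $|a|=\|P_1\phi_aP_1\|$. By dilation covariance, $\|P_R\phi_aP_R\|=R^h|a|$ for all $R>0$. So the constants in \eqref{smear} are uniform for $|a|\le1$.

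Fix a nonzero $f\ge0$ supported in $I$. Truncating the polar decomposition of $\overline{\phi_a(f)}$ at height $K$ gives $x\in\cA(I)$ with
\[
\|x\|\le K,\qquad\|x\Omega\|\le\|\phi_a(f)\Omega\|,\qquad\|(\phi_a(f)-x)P_1\|\le C|a|^2/K.
\]
The maps $a\mapsto\phi_a(f)\Omega$ and $a\mapsto e^{-H}\phi_a(f)\Omega$ are nonzero multiples of isometries for the hermitian norm. By (i), a sequence with $|a_j|\le1$ therefore has a subsequence which is Cauchy in the hermitian norm. By (iii), applied to truncations of the differences, $P_{E/2}\phi_{a_j}(f)P_{E/2}$ is Cauchy along this subsequence. The Fourier transform of $f$ does not vanish on $[-E,E]$, so smearing once more with a Schwartz function recovers $P_{E/2}\phi_{a_j}P_{E/2}$. Thus the subsequence is Cauchy for $|\cdot|$. The unit ball is totally bounded, and the dimension is finite.
\end{proof}

\section{The free boson realization}

The following is the main theorem of the paper.

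\begin{thm}\label{main}
For a simple unitary vertex operator algebra $V$ the following conditions are equivalent, and they hold whenever $V$ is strongly finitely generated.

(a) $V$ is bounded.

(b) There are a Euclidean space $\h$, a vector $\rho\in\h$, a simple unitary rational $C_2$-cofinite vertex operator algebra $W$, and an injective homomorphism of vertex algebras $\nu:V\to M(\h)\otimes W$ commuting with $\theta$, such that
\[
\nu(\omega)=\omega_\h+\omega_W+T\rho .
\]
In (b) the map $\nu$ preserves weights and $c=\dim\h+c_W+12(\rho,\rho)$. If $V$ is not $C_2$-cofinite, we may take $\h\ne0$.
\end{thm}

The algebra $M(\h)$ is a unitary conformal subalgebra of a lattice vertex operator algebra. So we obtain:

\begin{cor}\label{ado}
Every strongly finitely generated simple unitary vertex operator algebra is isomorphic to a $\theta$-stable graded vertex subalgebra of a simple unitary rational $C_2$-cofinite vertex operator algebra.
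\end{cor}

We prepare the proof with four lemmas. In all of them $V$ is a bounded simple unitary vertex operator algebra which is not $C_2$-cofinite.

\begin{lem}\label{limit}
There are a Hilbert space $\cK$, an operator $H\ge0$, and mutually local fields $\phi_a$, $a\in V$, with a cyclic unit vector $\Omega\in\ker H$, satisfying the hypotheses of Lemma \ref{strong}. Their correlation functions obey the operator product expansion of $V$, and $(\phi_\omega\Omega,\Omega)=-4$.
\end{lem}

\begin{proof}
For infinitely many $n$ there is a unit vector $v_n\in V_n$ orthogonal to $C_2(V)$. By \eqref{inv}, $a[m]v_n=0$ for $m>\wt a$. Commuting a mode of this kind to the right and using induction on $k$, we get
\begin{equation}\label{slope}
a^1[m_1]\cdots a^k[m_k]v_n=0\qquad\text{if}\quad\sum m_j>\sum\wt a^j .
\end{equation}
Put $\lambda=\sqrt n$ and $\xi_n=D_\lambda v_n$. Let $\cP$ be the algebra of operators on $\cS$ generated by the $\phi_a(f)$ with $f\in C_c^\infty(\R)$.

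We first show that $(X\xi_n,\xi_n)$ is bounded for each $X\in\cP$. For $g\in C_c^\infty(\R)$ we have
\begin{equation}\label{coef}
D_\lambda^{-1}\Theta(g)D_\lambda=\sum_mc_mL(m),\qquad
|c_m|\le C_p\lambda^{-2}(1+|m|/\lambda)^{-p}\quad\text{for all }p,
\end{equation}
and $\lambda^2c_0\to\frac2\pi\int g$. Sequences of operators with such coefficients are closed under commutators, up to bounded scalars. Split each into its parts with $m\le-3$, $|m|\le2$ and $m\ge3$. In the expectation of a product at $v_n$ we may reorder the factors, at the cost of shorter products. After reordering, the outer parts contribute zero by \eqref{slope}. The middle parts have norm $O(n/\lambda^2)=O(1)$ on weights near $n$. So all moments of $\Theta(g)$ at $\xi_n$ are bounded.

For general $X$, choose $g=1$ near an interval containing all the supports. Apply \eqref{loc} to the first factor, move the powers of $\Theta(g)$ to the right using $[\Theta(g),\phi_a(f)]=i\phi_a(f')$, and repeat. This proves the boundedness.

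By \eqref{slope} and locality, the $k$-point functions at $\xi_n$ are boundary values of rational functions
\[
p_n(x_1,\dots,x_k)\prod_{j<l}(x_j-x_l)^{-N}\prod_j(1+x_j^2/\lambda^2)^{-d},
\]
where $N$, $d$ and a bound for the degree of the polynomial $p_n$ are independent of $n$. The $p_n$ are bounded as distributions, so their coefficients are bounded. Pass to a subsequence on which all of them converge. The limits are rational and still obey the operator product expansion. They define a state on $\cP$. Let $(\cK,\Omega)$ be its GNS representation.

The vector $\xi_n$ is an eigenvector of $H_\lambda=H+\lambda^{-2}\Theta(x^2)$, and $[\Theta(x^2),X]\in\cP$. Hence the limit state is translation invariant. We write $H$ also for the generator of translations on $\cK$. The invariant space $\cP\Omega$ is a core for all its powers. With $u_n=D_\lambda^{-1}X\xi_n$ we have
\begin{equation}\label{energy}
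(HX\Omega,X\Omega)=\lim\frac2\lambda\bigl((L(0)-n)u_n,u_n\bigr).
\end{equation}
Let $Z$ be the span of the vectors $a^1[m_1]\cdots a^k[m_k]v_n$ with $\sum\wt a^j\le R$. For some $R$ depending only on $X$, the homogeneous components of $u_n$ lie in $Z$. By \eqref{slope} the weights of $Z$ are at least $n-R$. Thus $H\ge0$.

The space $Z$ is stable under $L(m)$ for $m\ge3$. Let $Z(\ell)$ be its part of weight at most $n-R+\ell$. For $\lambda\le N\le\ell$, let $\beta$ be the largest norm, as a form on $Z(\ell)$, of an operator $\sum_{|m|\le N}b_mL(m)$ with $|b_m|\le1$. Lemma \ref{dyadic} gives
\[
\beta\le C(n+\ell)+C(\ell N\beta+\ell N^3)^{1/2},\qquad\text{so}\qquad\beta\le C\ell N .
\]
Write $u_n=\sum_{j\ge0}u^j$, where the weights of $u^j$ lie in $n-R+[j\lambda,(j+1)\lambda)$. For $j\ge l$ take $\ell=(j+1)\lambda$ and $N=(j-l+1)\lambda$. Then \eqref{coef} gives
\[
\Bigl|\Bigl(\sum_mc_mL(m)u^j,u^l\Bigr)\Bigr|\le C(j+1)(1+j-l)^{-3}\|u^j\|\,\|u^l\| ,
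\]
and the same bound holds with $u^j$ and $u^l$ interchanged. The constant does not depend on $n$ or $R$. Summing and using \eqref{energy}, we obtain
\[
|(\Theta(g)\xi,\xi)|\le C_g((1+H)\xi,\xi)\qquad(\xi\in\cP\Omega).
\]

Since $[H,\Theta(g)]=i\Theta(g')$, commutation and interpolation show that $\Theta(g):\cK^{t+1}\to\cK^t$ is bounded for all $t$. The inequality \eqref{loc} passes to the limit. So for $f$ supported in a fixed interval, $\phi_a(f):\cK^k\to\cK$ has norm at most $C\|f\|_{C^d}$. The delta function is a finite sum of derivatives of compactly supported $C^d$ functions. Hence these operators come from a field $\phi_a$. Finally, $nc_0\to\frac2\pi\int g$ gives $(\phi_\omega\Omega,\Omega)=-4$.
\end{proof}

The next lemma is the central step.

\begin{lem}\label{grading}
There are a vertex algebra $A=\bigoplus_{w\ge0}A_w$ with an involution $\theta$ preserving the grading, a ground state $\tau$ vanishing on $A_w$ for $w>0$, and a homomorphism $\mu:V\to A$ commuting with $\theta$, with the following properties.

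(1) For $a\in V_h$ we have $\mu(a)=\sum_{w=0}^ha^{(w)}$ with $a^{(w)}\in A_w$, and these components generate $A$.

(2) Every element of $A$ is bounded, $TA_0=0$, $\tau(\omega^{(0)})=-4$, and $\mu(\omega)_0=T$ on $A$.
\end{lem}

\begin{proof}
Let $\cM_t$ be the von Neumann algebra on $\cK$ generated by the closures of the fields smeared in $(t,\infty)$. By Lemma \ref{strong}, the fields smeared in $(-\infty,t)$ are affiliated with $\cM_t'$. Since $H\ge0$, the Reeh--Schlieder argument shows that $\Omega$ is cyclic for both $\cM_0$ and $\cM_0'$. Let $\Delta$ be the modular operator, and put $G_r=\Delta^{-i(\log r)/2\pi}$ for $r>0$. By Theorem \ref{known}(4),
\[
G_rHG_r^{-1}=rH,\qquad G_r\cM_tG_r^{-1}=\cM_{rt}.
\]
Thus $\phi_a^r=G_r\phi_aG_r^{-1}$ is a field. It is affiliated with $\cM_t$ when smeared to the right of $t$, and with $\cM_t'$ when smeared to the left. So all the $\phi_a^r$ are mutually local.

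Let $(A,\tau)$ be generated by them as in Lemma \ref{rec}, and put $\mu(a)=\phi_a$. This is a homomorphism, because the norm of $\mu(a)_n\mu(b)-\mu(a_nb)$ is computed from the correlation functions of Lemma \ref{limit}. By cyclicity and analytic continuation, the vectors $|\mu(b)(i)\>$ are dense in $\cK$.

We claim that $\phi_a^r$ is a polynomial in $r$ of degree at most $h=\wt a$. Let $b\in V$ be homogeneous and write
\[
\<\phi_b(z)\phi_a^r(w)\>=\sum_jc_j(r)(z-w)^{-j}.
\]
The function $\|e^{-sH}\phi_a\Omega\|$ is nonincreasing, and it is $O(s^{-h})$ as $s\to0$ by the operator product expansion. Therefore
\[
\|e^{-sH}\phi_a^r\Omega\|=\|e^{-(s/r)H}\phi_a\Omega\|\le C\bigl(1+(r/s)^h\bigr).
\]
By the Cauchy--Schwarz inequality only $0\le j\le d=h+\wt b$ occur, and $|c_j(r)|\le C(1+r)^h$.

Let $f,g$ be supported in compact subintervals of $(0,\infty)$, and let $\Sigma$ be the interval of ratios $x/y$ with $x,y$ in these subintervals. Consider $\Gamma(r)=(\phi_b(f)G_r\phi_a(g)\Omega,\Omega)$. By the KMS condition, $\Gamma$ extends to a bounded holomorphic function on $0<\arg r<2\pi$, continuous up to the boundary. Its value at $\arg r=2\pi$ is the expectation with the two fields in the opposite order. For $r\notin\Sigma$ the fields commute, so the two boundary values agree. Hence $\Gamma$ is holomorphic on the Riemann sphere minus $\Sigma$. For positive $r\notin\Sigma$,
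\begin{equation}\label{kms}
\Gamma(r)=\sum_{j=0}^dc_j(r)\iint\frac{f(x)g(y)}{(x-ry)^j}\,dx\,dy .
\end{equation}

Given $r_0\in\C$, choose distinct positive numbers $x_0,\dots,x_d$ different from $r_0$. Take $g$ close to the delta function at $1$ and $f$ close to the delta function at $x_l$, for $l=0,\dots,d$. At $r_0$ the matrix of the resulting system \eqref{kms} is close to the invertible Vandermonde matrix $((x_l-r_0)^{-j})$. Solving the system gives a function which is meromorphic on the sphere minus finitely many real intervals, is holomorphic at $r_0$, and agrees with $c_j$ on the positive axis wherever the system is defined and invertible. Any two such functions agree for large positive $r$, and hence on their connected common domain. So $c_j$ is entire and meromorphic at infinity. By the growth bound it is a polynomial of degree at most $h$.

The vectors $|\mu(b)(i)\>$ are dense and $u\mapsto|u(i)\>$ is injective. So Lagrange interpolation gives $\phi_a^r=\sum_{w=0}^hr^wa^{(w)}$ in $A$, which is the claim.

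Correlation functions are unchanged if each $\phi(z)$ is replaced by $(G_r\phi G_r^{-1})(rz)$. Hence $A$ has a $\mathbb Z$-grading with $\wt a^{(w)}=w$, and $\tau$ is supported in weight zero. For $u\in A_w$ the norm of $|u(is)\>$ is proportional to $s^{-w}$ and is nonincreasing in $s$. So $A_w=0$ for $w<0$, and $TA_0=0$. In particular $A_0$ is central.

Finally, $\delta=\mu(\omega)_0-T$ is a derivation vanishing on $\mu(V)$. Since $A_0$ is central and $\mu(\omega)$ has components of weights $0,1,2$, we have $\tau\delta=0$. Thus $\<\mu(b)(z)\,(\delta u)(w)\>=0$ for all $b$ and $u$. By density, $\delta=0$.
\end{proof}

\begin{lem}\label{fibre}
The algebra $A$ has a graded quotient $\tV$, compatible with $\theta$, such that $\tV_0=\C\1$, the inequality \eqref{pos} holds, $\ve$ is a ground state for which every element is bounded, and the image of $\omega^{(0)}$ is nonzero.
\end{lem}

\begin{proof}
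By \eqref{bdd}, the commutative algebra $A_0$ acts by bounded operators on its completion for the form $\tau(\theta z'\cdot z)$. Since $\tau(\omega^{(0)})\ne0$, the $C^*$-algebra it generates has a character $\chi$ with $\chi(\omega^{(0)})\ne0$.

The projection $\ve:A\to A_0$ defines $A_0$-multilinear correlation functions with values in $A_0$. For a formal linear combination $\xi$ of symbols $|u^1(z_1)\cdots\>$, let $[\xi,\xi]\in A_0$ be the corresponding inner product. Then $\|z\xi\|^2=\tau(\theta z\cdot z\,[\xi,\xi])$ for $z\in A_0$. Hence $[\xi,\xi]$ is a positive operator, and $\chi([\xi,\xi])\ge0$.

The same reasoning applies to $C^2[\xi,\xi]-[B\xi,B\xi]$, where $B$ is a translation by a point of the closed upper half-plane or one of the maps \eqref{bdd}, and $C$ bounds its norm. So $\chi\circ\ve$ is a ground state for which all elements are bounded. The elements $u$ with $|u(i)\>=0$ are those whose correlation functions all vanish. They form a graded $\theta$-stable ideal, and we let $\tV$ be the quotient.
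\end{proof}

\begin{lem}\label{step}
There are a Euclidean space $\h\ne0$, a vector $\rho\in\h$, a bounded simple unitary vertex operator algebra $U$, and an embedding $V\to M(\h)\otimes U$ which commutes with $\theta$ and sends $\omega$ to $\omega_\h+\omega_U+T\rho$.
\end{lem}

\begin{proof}
We work in $\tV$, with grading operator $N$. Write $\mu(\omega)=t\1+J+e$, where $J\in\tV_1$ and $e\in\tV_2$ are $\theta$-fixed and $t\ne0$. Comparing degrees in $\mu(\omega)_0=T$ gives $J_0=0$ and $e_0=T$. The Virasoro relations for $\omega$, together with $J_1e=e_1J$, give
\begin{equation}\label{rel}
e_1e=2e,\qquad e_3e=\tfrac c2\1,\qquad e_1J=J_1e=J,\qquad J_1J=2t\1 .
\end{equation}
In particular $J\ne0$.

We first show that $e_1=N$. The difference $D=e_1-N$ is a derivation of degree zero which commutes with $\theta$ and $J_1$. It is skew-symmetric for the definite forms \eqref{pos}, so it has no nonzero real eigenvalue. For $a\in V_h$ the equation $\omega_1a=ha$ reads
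\[
(D+w-h)a^{(w)}=-J_1a^{(w+1)} .
\]
So $Da^{(h)}=0$. Applying $D$ and descending on $w$ gives $Da^{(w)}=0$ for all $w$. Hence $D=0$.

Since $J_0=0$, the operator $J_1$ is a locally nilpotent derivation. By \eqref{rel}, $\exp(J_1)e=e+J+t\1$. Therefore $\nu=\exp(-J_1)\mu$ is a homomorphism commuting with $\theta$, and $\nu(\omega)=e$. It is injective because $V$ is simple.

Next we show that $\dim\tV_1<\infty$. The $\theta$-fixed vectors of weight one form a real Lie algebra with the invariant inner product $-x_1y$. Applying \eqref{pos} to $b_{-1}b$, with $b=x+iy$, gives $2\|[x,y]\|^2\le(\|x\|^2+\|y\|^2)^2$. So the bracket extends continuously to the completion.

Let $x^1,\dots,x^d$ be commuting orthonormal elements of the completion. Approximate them in $\tV_1$ and form $S=\sum_jx^j_{-1}x^j$. Then $e_3S\to-d$ and $S_3S\to2d$. The Cauchy--Schwarz inequality for \eqref{pos} gives $d^2\le\frac c2\cdot2d$, so $d\le c$. The complexified completion is a separable $L^*$-algebra. By \cite{S} it is an orthogonal sum of its centre and of simple ideals, each finite-dimensional or a classical algebra of Hilbert--Schmidt operators. If its dimension were infinite, $d$ could be arbitrarily large.

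We can now choose a $\theta$-fixed $\rho\in\tV_1$ with $e_2u=-2\rho_1u$ for all $u\in\tV_1$. Put $\widetilde\omega=e-T\rho$ and $\Lambda=\widetilde\omega_2$. Then
\[
\widetilde\omega_0=T,\qquad\widetilde\omega_1=N+\rho_0,\qquad
\Lambda\tV_1=0,\qquad[\Lambda,T]=2\widetilde\omega_1 .
\]
Skew symmetry gives $\rho_0e=\rho_0\rho=0$, so $\rho_0$ commutes with $\Lambda$. We claim that $\rho_0=0$. If $u,v\in\tV_w$ are killed by $\Lambda$, the commutator formula gives
\[
0=\Lambda(u_{2w-2}v)=2(\rho_0u)_{2w-1}v .
\]
Taking $v=\theta\rho_0u$ shows that $\rho_0u=0$. This settles weight one. If $\rho_0=0$ in weights below $w\ge2$, the $sl_2$ relations show that $\Lambda T$ is invertible on $\tV_{w-1}$. Then $\tV_w\subset\ker\Lambda+T\tV_{w-1}$, and the claim follows by induction.

So $\widetilde\omega$ is a Virasoro vector with the given grading. By Lemma \ref{unit}, $\tV$ is unitary. By Proposition \ref{finite}, it is a vertex operator algebra. Let $\h$ be the space of $\theta$-fixed $x\in\tV_1$ with $x_0=0$. It contains $J\ne0$ and $\rho$. By the Stone--von Neumann theorem \cite[Theorem 1.7.3]{FLM}, $\tV=M(\h)\otimes U$, where $U$ is the commutant of $M(\h)$. The algebra $U$ is $\theta$-stable, unitary and bounded, with Virasoro vector $\widetilde\omega-\omega_\h$.
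\end{proof}

We can now prove Theorem \ref{main}.

\begin{proof}
Assume (a). We use induction on the integer part of $c\ge0$. If $V$ is $C_2$-cofinite, it is rational by Theorem \ref{known}(5), and we take $W=V$ and $\h=0$. Otherwise apply Lemma \ref{step}. The vector $\omega_\h+T\rho$ has central charge $\dim\h+12(\rho,\rho)$. Hence
\[
0\le c_U=c-\dim\h-12(\rho,\rho)\le c-1 .
\]
In particular this case does not occur for $c<1$. By induction, $U$ embeds in some $M(\h')\otimes W$ with background charge $\rho'$. The composite embeds $V$ in $M(\h\oplus\h')\otimes W$ with background charge $\rho+\rho'$. This proves (b). The map preserves weights because $(T\rho)_1=-\rho_0=0$.

Assume (b). The algebra $M(\h)\otimes W$ is strongly finitely generated, so it is bounded by Proposition \ref{sfg}. Its $\theta$-stable graded subalgebra $\nu(V)$ is then bounded too. The assertion on strongly finitely generated $V$ is Proposition \ref{sfg}.
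\end{proof}

\section{The structure of bounded unitary algebras}

In this section we read off some consequences of the realization.

\subsection{A converse}

Let $\h,\rho,W$ be any data as in Theorem \ref{main}(b), and put $e=\omega_\h+\omega_W+T\rho$. Let $V$ be a $\theta$-stable vertex subalgebra of $M(\h)\otimes W$ with $e\in V$ and $e_2V_1=0$. The inequality \eqref{pos} does not involve the Virasoro vector, so it passes to $V$. By Lemma \ref{unit}, $(V,e)$ is unitary. Hence \emph{the bounded simple unitary vertex operator algebras are exactly the algebras obtained in this way.} For $W=\C$ this is the construction of \cite{BS} and \cite{CTW2}.

\subsection{Unitary modules}

\begin{cor}
A bounded simple unitary vertex operator algebra which is not $C_2$-cofinite has an irreducible unitary ordinary module of every lowest weight $h\ge(c-1)/24$.
\end{cor}

\begin{proof}
Take a realization with $\h\ne0$. For $\lambda\in\h$, let $F_\lambda$ be the Fock module on which $x_0$ acts by $-(\rho,x)-i(\lambda,x)$ for $x\in\h$. Its usual positive form satisfies $x_n^*=-x_{-n}-2(\rho,x)\delta_{n,0}$. This is \eqref{inv} for the generator $x$ and the Virasoro vector $\nu(\omega)$. Condition \eqref{inv} says that a map into the contragredient module is a module map, so it may be checked on generators.

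Hence $F_\lambda\otimes W$ is a unitary ordinary $V$-module. Its lowest weight space is one-dimensional, of weight $\frac12((\rho,\rho)+(\lambda,\lambda))$, and generates an irreducible submodule. Finally, $\frac12(\rho,\rho)=(c-\dim\h-c_W)/24\le(c-1)/24$.
\end{proof}

\subsection{Conformal embeddings}

Define the effective central charge by
\[
\tilde c=\frac6{\pi^2}\limsup_{t\to0^+}\,t\log\sum_ne^{-tn}\dim V_n .
\]

\begin{cor}
Let $V$ be a bounded simple unitary vertex operator algebra. Then $\tilde c\le c-12(\rho,\rho)$ for every realization. If $\tilde c=c$, then $V$ is a unitary subalgebra, with the same Virasoro vector, of a simple unitary rational $C_2$-cofinite vertex operator algebra.
\end{cor}

\begin{proof}
By modular invariance \cite{Z} and Theorem \ref{known}(5), the effective central charge of $W$ is at most $c_W$. Since $\nu$ preserves weights, $\tilde c\le\dim\h+c_W$. If $\tilde c=c$, then $\rho=0$, and the embedding of Corollary \ref{ado} is conformal.
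\end{proof}

\subsection{Cosets of affine algebras}

Let $\mathcal L(k,0)$ be the simple affine vertex operator algebra of $\g$ at a positive integral level $k$. It is unitary and strongly finitely generated. So the commutant of any unitary subalgebra is bounded, whether or not generators for the commutant are known. For the Heisenberg subalgebra the commutant is $K(\g,k)$, which is $C_2$-cofinite \cite{DW}, \cite{ALY}, and we may take $\h=0$.

The unitary solutions of the Virasoro master equation \cite{HK} give further commutants, and their central charges can be irrational. Theorem \ref{main} realizes each of them inside some $M(\h)\otimes W$. Since $c_W$ is rational \cite{DLM}, any irrationality of the central charge comes from the background charge $\rho$.

\end{document}
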